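\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Mod}{\mathsf{MCG}}
\newcommand{\SU}{{\mathsf{SU}(2)}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}

\title[Action of non-elementary groups]
{Action of non-elementary groups of mapping classes on representation varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be the 4-holed sphere or the 1-holed torus, and let $\X_c$ be its
relative $\SU$-character variety with boundary traces $c$. For almost all $c$,
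every subgroup of the mapping class group which contains a free group of rank two
acts ergodically on $\X_c$. The subgroup need not contain any Dehn twist.
The main step is a general theorem: a free group of real-analytic area-preserving
diffeomorphisms of a closed surface, subject to a mild separation condition,
is ergodic as soon as it is topologically transitive.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be a compact oriented surface of genus $g$, with boundary
curves $B_1,\dots,B_n$, fundamental group $\pi$ and mapping class group $\Mod$.
Put $I=[-2,2]$. For $c\in I^n$, the relative character variety is
$$
\X_c=\{\rho\in\Hom(\pi,\SU):\ \tr\,\rho(B_i)=c_i \text{ for } 1\le i\le n\}/\SU .
$$
Its smooth part carries a $\Mod$-invariant symplectic form $\omega$ of finite
volume, and $\Mod$ acts ergodically \cite{Go}.

How small can an ergodic subgroup be? Goldman and Xia \cite{GX} proved ergodicity,
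for almost all $c$, of the Johnson kernel of $\Sigma_{1,2}$ and of a group generated
by two Dehn twists of $\Sigma_{0,4}$. Funar and March\'e \cite{FM} treated the Johnson
kernel of closed surfaces, and Bouilly \cite{Bo} treated the Torelli group for other
compact targets. These proofs start from Dehn twists, which move points along the orbits
of Hamiltonian flows. The ergodic theorems of Cantat and Dujardin \cite{CD} for
projective surfaces likewise assume a parabolic element. See also \cite{CDM} for
stationary measures of the whole mapping class group of $\Sigma_{0,4}$, and \cite{MW}
for topological transitivity of normal subgroups. At the other extreme, a single
Dehn twist preserves a trace function, and a single pseudo-Anosov class can fail to be
ergodic \cite{Br,FGLM}.

Between these extremes lie the groups of pseudo-Anosov classes, such as
Schottky groups, to which the method of twists does not apply. Call a subgroup of
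$\Mod$ {\em non-elementary\/} if it contains a free group of rank two. We show that
when $\X_c$ is two-dimensional, no further hypothesis is needed.

\begin{thm}\label{thm:main}
Suppose $(g,n)=(0,4)$ or $(1,1)$. For all $c$ outside a null subset of $I^n$, every
non-elementary subgroup of $\Mod$ acts ergodically on $\X_c$.
\end{thm}

Most of the proof has nothing to do with representations. Let $X\subset\R^N$ be a closed
connected real-analytic surface with a real-analytic area form $\omega$, and let $\mu$
be the normalized area. Let $\Gamma$ be a free group of rank two acting on $X$ by
real-analytic diffeomorphisms preserving $\omega$. Write $|g|$ for word length and
$\exp_m$ for the $m$-fold iterated exponential. The action is {\em separated\/} if, for
some $m$,
$$
\max_{x\in X}|g(x)-x|\ \ge\ 1/\exp_m(|g|)\qquad\text{for all } g\in\Gamma\setminus\{1\}.
$$
Every discrete faithful action is separated, but the condition is much weaker than
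discreteness.

\begin{thm}\label{thm:general}
A separated action is ergodic if and only if it is topologically transitive.
\end{thm}

No expansion is assumed here, in contrast with the ergodicity argument of Dolgopyat
and Krikorian \cite{DK}. We consider the Lyapunov exponent of random products in $\Gamma$.
Where it is positive, an invariant set contains a grid of stable manifolds. Where it
vanishes, a counting argument gives elements close to the identity on a complex ball.
Their commutators follow Hamiltonian flows very accurately, and take the place of Dehn twists.
The difficulty is that these flows change with the scale, and may be almost
parallel. We show that they are transverse enough at {\em every\/} scale, and deduce that the
invariant set contains an open set, up to a null set. In both cases an invariant set
leaves a topological obstruction, which on $\X_c$ is excluded by the theory of prime ends.

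The iteration of commutators is due to Ghys \cite{Gh1}, following Zassenhaus, and was
applied to character varieties by Rebelo and Roeder \cite{RR}. Counting arguments like
ours appear in \cite{DKN,HKR}. The interpolation of a map by a flow is due to Ne\u{\i}shtadt
\cite{Ne}, and the topological input to Mather \cite{Ma} and Ushiki \cite{Us}.
The argument uses dimension two throughout. It does not settle surfaces of higher
complexity, the exceptional values of $c$, or the question of which cyclic
pseudo-Anosov groups are ergodic.

\section{Commutators and Hamiltonian flows}

Let $\Delta_r\subset\C^d$ be the polydisc of radius $r$ about $0$, where $d=1$ or $2$
and $1\le r\le4$. Let $\|\cdot\|_r$ be the supremum norm on $\Delta_r$. All maps and
tensors in this section are holomorphic. The {\em size\/} of a map $g$ on $\Delta_r$ is
$\|g-\id\|_r$. When $d=2$ we put $\omega=dz_1\wedge dz_2$, and call $g$ {\em symplectic\/} if
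$g^*\omega=\omega$. The time-one map of a vector field $V$ is $\exp V$. The letter $C$
denotes constants which may change from line to line.

\begin{lem}\label{lem:comm}
Fix $L$, and let $\delta$ be sufficiently small. A word of length at most $L$ in maps of
size at most $\delta$ on $\Delta_r$ has size at most $L\delta$ on $\Delta_{r-\sqrt\delta}$.
If the word lies in the commutator subgroup, its size there is at most $\delta^{1.4}$.
\end{lem}
\begin{proof}
Each letter moves a point by at most $\delta$. By Cauchy's estimate, the displacement of
the word is the sum of the displacements $\pm(g_i-\id)$ of its letters, up to
$O_L(\delta^{3/2})$.
\end{proof}

\begin{prop}\label{prop:log}
Let $\delta$ be small. Put $r'=r-\delta^{1/7}$ and $\epsilon=\exp(-\delta^{-1/4})$.
\begin{enumerate}
\item If $g$ has size at most $\delta$ on $\Delta_r$, there is a vector field $V$ with
$\|V\|_{r'}\le3\delta$ and $\|\exp V-g\|_{r'}\le\epsilon$. It can be taken Hamiltonian if
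$g$ is symplectic, and also real if $g$ is real.
\item If $\|V\|_r,\|W\|_r\le3\delta$, then
$\|V-W\|_{r'}\le2\|\exp V-\exp W\|_{r-\sqrt\delta}+\epsilon$.
\item If $\|V\|_r\le3\delta$ and $\Theta$ is a function, vector field or $2$-form, then
$$\|\Lie_V\Theta\|_{r'}\le2\|(\exp V)^*\Theta-\Theta\|_{r-\sqrt\delta}+\epsilon\|\Theta\|_r .$$
\end{enumerate}
\end{prop}
\begin{proof}
Put $\tau=\sqrt\delta$ and $m=\lceil\delta^{-1/3}\rceil$. For the flow $\phi_s$ of $V$, set
$$
N(V)=\exp V-\id-V=\int_0^1(V\circ\phi_s-V)\,ds,\qquad A_V\Theta=\int_0^1\phi_s^*\Theta\,ds .
$$
For fields of norm at most $3\delta$ on $\Delta_a$, Cauchy's estimate gives
$$
\|N(V)-N(W)\|_{a-\tau}\le C\tau\|V-W\|_a,\qquad
\|A_V\Theta-\Theta\|_{a-\tau}\le C\tau\|\Theta\|_a .
$$
Iterating either inequality $m$ times gains a factor smaller than $e^{-m}$ and loses
$O(\delta^{1/6})$ in radius. Apply this to the identities
$$
V-W=(\exp V-\exp W)-(N(V)-N(W)),\qquad (\exp V)^*\Theta-\Theta=A_V\Lie_V\Theta .
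$$
This proves (2) and (3), even with $e^{-m}$ in place of $\epsilon$.

For (1), put $V_0=0$ and $V_{i+1}=g-\id-N(V_i)$. Then $V_m$ has norm at most $2\delta$, and
$\exp V_m-g=V_m-V_{m+1}$ has norm at most $e^{-m}$. If $g$ is symplectic, the argument for
(3) with $\Theta=\omega$ shows that $\operatorname{div}V_m=O(e^{-m}/\tau)$. Subtract
$\int_0^{z_1}\operatorname{div}V_m$ from the first component of $V_m$. All these operations
preserve reality.
\end{proof}

We call $V$ a {\em logarithm\/} of $g$.

\subsection{Solvable groups}
Fix a sequence $t=t_\nu\to\infty$ and a nonprincipal ultrafilter on the indices. In this
subsection all objects are sequences indexed by $\nu$, and an inequality is required to
hold on a set in the ultrafilter. A number $a$ is
\begin{itemize}
\item {\em moderate\/} if $|a|\le\exp(t^{1+\kappa})$ for every $\kappa>0$;
\item {\em negligible\/} if $|a|\le\exp(-t^{1+\kappa})$ for some $\kappa>0$;
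\item {\em tiny\/} if $|a|\le t^{-M}$ for every $M$.
\end{itemize}
Moderate numbers modulo negligible ones form a field $\K$. A tensor has one of these
properties if its norm on $\Delta_r$ does, for some fixed $r>1$. A map is tiny if its size
is. We write $\equiv$ for equality up to a negligible error.

By the three circles theorem, a moderate tensor is negligible as soon as its norm is
negligible on one polydisc of radius $t^{-4}$ centered in $\overline\Delta_{1/2}$. Indeed,
enlarging this polydisc costs only a factor $O(\log t)$ in the exponent.

Tiny maps modulo $\equiv$ form a group. By Proposition~\ref{prop:log}, a tiny map $g$ has a
tiny logarithm $V_g$, unique modulo $\equiv$, and for moderate $\Theta$,
\begin{equation}\label{eq:inv}
g^*\Theta\equiv\Theta\iff\Lie_{V_g}\Theta\equiv0 .
\end{equation}
Uniqueness gives $h^*V_g\equiv V_{h^{-1}gh}$. Hence $gh\equiv hg$ if and only if
$[V_g,V_h]\equiv0$. Hamiltonian fields satisfy $\iota_{[V,W]}\omega=-d\big(\omega(V,W)\big)$.
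So for symplectic $g$ and $h$,
\begin{equation}\label{eq:commute}
gh\equiv hg\iff\omega(V_g,V_h)\text{ is congruent to a constant.}
\end{equation}

\begin{lem}\label{lem:zoom}
Let $V$ be a moderate vector field with $V\not\equiv0$. There are new coordinates,
identifying $\Delta_2$ with a small region, in which $V$ is a non-negligible constant
times $\partial/\partial z_d$. Tiny maps remain tiny. A moderate tensor remains moderate,
and it is negligible in the new coordinates only if it is negligible in the old.
\end{lem}
\begin{proof}
As $r$ goes from $1/4$ to $1/2$, the function $\log\|V\|_r$ increases by at most $t^{1.1}$.
So $\|V\|_{r+t^{-2}}\le2\|V\|_r$ for some such $r$. Choose $z\in\overline\Delta_r$ with
$|V(z)|=\|V\|_r$. Within distance $O(t^{-3})$ of $z$, Cauchy's estimate gives
$V=V(z)+o(|V(z)|)$. Magnify this region by $t^3$ and take flow-box coordinates for the
normalized field, which is almost constant. The last assertion is the consequence of the
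three circles theorem noted above.
\end{proof}

\begin{prop}\label{prop:solv}
There is an absolute constant $\ell\ge3$ such that every solvable group $G$ of tiny
symplectic maps modulo $\equiv$ has derived length at most $\ell$.
\end{prop}
\begin{proof}
Let $A$ be the last nontrivial term of the derived series. It is abelian and normal in $G$.
By \eqref{eq:commute}, $\omega(V_a,V_b)$ defines an element of $\K$ for all $a,b\in A$.

Suppose first that $\omega(V,W)\not\equiv0$ for the logarithms $V,W$ of two elements of $A$.
Every vector field $U$ satisfies
$$\omega(V,W)\,U=\omega(U,W)\,V+\omega(V,U)\,W .$$
So if $g\in G$ commutes with these two elements, then $V_g\in\K V+\K W$. It follows that $G$
acts linearly on the plane $\K V+\K W$. By \eqref{eq:inv}, the elements of the kernel have
their logarithms in this plane, so the kernel is abelian. The image is a solvable subgroup of
$\mathsf{GL}(2,\K)$, and by Zassenhaus's theorem \cite{Za} such groups have bounded derived
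length.

Otherwise $\omega(V_a,V_b)\equiv0$ for all $a,b\in A$. Straighten a nonzero $V_a$ by
Lemma~\ref{lem:zoom}. For $g\in G$ we have $\omega(g^*V_a,V_a)\equiv0$, so
$z_1\circ g\equiv\varphi_g(z_1)$ for a tiny map $\varphi_g$ of one variable. The assignment
$g\mapsto\varphi_g$ is a homomorphism. If $g$ and $h$ lie in its kernel, then
$V_gz_1\equiv V_hz_1\equiv0$ by \eqref{eq:inv}. Hence $\omega(V_g,V_h)\equiv0$, and the
kernel is abelian.

If the image is nontrivial, take a nontrivial element in the last term of its derived
series, and straighten its logarithm $v$ by Lemma~\ref{lem:zoom}. Each $\varphi_g^*v$ commutes
with $v$, so $\varphi_g''\equiv0$. Thus the image consists of affine maps, and is metabelian.
In this case $G$ has derived length at most $3$.
\end{proof}

Define words by $w_0=x$ and $w_{i+1}=[w_i,w_i']$, where $w_i'$ is a copy of $w_i$ in new letters.
Put $w=w_\ell$, a word in $q=2^\ell$ letters. A group satisfies the law $w$ exactly when its
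derived length is at most $\ell$. The next lemma concerns individual maps rather than sequences.

\begin{lem}\label{lem:descent}
There is an $N_0$ with the following property. Let $t\ge N_0$, and let $\mathbf g$ be a
$q$-tuple of symplectic maps of size at most $t^{-N_0}$ on $\Delta_2$, with
$\|w(\mathbf g)-\id\|_1\ge e^{-t}$. Then some $q$-tuple $\mathbf g'$ of words in $\mathbf g$,
of length at most $N_0$ and lying in the commutator subgroup, satisfies
$\|w(\mathbf g')-\id\|_1\ge\exp(-t^{1.1})$.
\end{lem}
\begin{proof}
Otherwise choose a counterexample for each $N_0=\nu$. These form a tuple of tiny maps,
which generates a group $G$ modulo $\equiv$. The commutator subgroup of $G$ satisfies
the law $w$, so $G$ is solvable. By Proposition~\ref{prop:solv}, $G$ itself satisfies $w$.
This contradicts $\|w(\mathbf g)-\id\|_1\ge e^{-t}$.
\end{proof}

\subsection{Transversality at every scale}
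Let $\Gamma$ be a separated action on $X$. Fix a small absolute constant $\eta>0$. A {\em Zassenhaus
chart\/} is a real holomorphic chart $\Delta_4$ of the complexification of $X$, in which $\omega$
is a constant multiple of $dz_1\wedge dz_2$, and in which two non-commuting elements of $\Gamma$
extend to maps of size at most $\eta$. In such a chart we normalize $\omega=dz_1\wedge dz_2$.

\begin{prop}\label{prop:ladder}
In a Zassenhaus chart there are elements $g_k,h_k\in\Gamma$ of size at most $\delta_k$ on
$\Delta_{9/4}$, and numbers $T_k\to\infty$, such that
\begin{enumerate}
\item $T_{k+1}=T_k^{1.1}$, and $\delta_kT_k^M\to0$ for every $M$;
\item the real Hamiltonian logarithms $V_k,W_k$ of $g_k,h_k$ satisfy
$\|\omega(V_k,W_k)\|_1\ge e^{-T_k}$ for all large $k$.
\end{enumerate}
\end{prop}
\begin{proof}
We first find tuples to which Lemma~\ref{lem:descent} applies. Let $a_0,b_0$ be the two given
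elements. Having defined $a_j,b_j$, put $x_i=a_j^ib_ja_j^{-i}$ and
$$a_{j+1}=w(x_1,\dots,x_q),\qquad b_{j+1}=w(x_{q+1},\dots,x_{2q}).$$
The $x_i$ are a free basis of the subgroup they generate, so $a_{j+1}$ and $b_{j+1}$ do not
commute. They are words in $a_j,b_j$ of bounded length $L$, lying in the commutator subgroup.
We choose $\eta$ so small that, by Lemma~\ref{lem:comm}, the sizes of $a_j,b_j$ on $\Delta_{7/2}$
tend to zero. Let $e^{-u_j}$ be the larger of their sizes on $\Delta_3$.

We claim that $u_j$ is bounded by a fixed iterated exponential of $j$. The word length $n$ of
$a_j$ is $O(L^j)$. Hence $a_j$ extends to a bounded $\C^N$-valued holomorphic map on the complex
$C^{-n}$-neighborhood of $X$. Apply the three circles theorem along a chain of at most $C^n$ balls
in this neighborhood. For a fixed $\theta\in(0,1)$ we get
$$\max_{x\in X}|a_j(x)-x|\le C\exp(-\theta^{C^n}u_j).$$
Separation now gives the claim.

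Put $t=(Le^{-u_j})^{-1/N_0}$. The $x_i$ have size at most $t^{-N_0}$ on $\Delta_{11/4}$ when $j$
is large. Suppose that, for all large $j$, both $a_{j+1}$ and $b_{j+1}$ had size less than $e^{-t}$ on
$\Delta_1$. The three circles theorem would give $u_{j+1}\ge C^{-1}e^{u_j/N_0}$. Then $u_j$ would
grow like a tower of height $j$, contrary to the claim. So there are arbitrarily large $t_0$, and
$q$-tuples in $\Gamma$ of size at most $\delta_0=t_0^{-N_0}$ on $\Delta_{11/4}$, on which $w$ has size
at least $e^{-t_0}$ on $\Delta_1$.

Take $t_0$ large, and put $t_{k+1}=t_k^{1.1}$ and $\delta_{k+1}=\delta_k^{1.4}$. Then
$\delta_k\le t_k^{-N_0}$. Repeated use of Lemmas~\ref{lem:descent} and~\ref{lem:comm} gives tuples
$\mathbf g_k$ of size at most $\delta_k$ on $\Delta_{5/2}$, with
$\|w(\mathbf g_k)-\id\|_1\ge e^{-t_k}$. Write $w(\mathbf g_k)=[g_k,h_k]$, where $g_k$ and $h_k$
are the values of $w_{\ell-1}$ on the two halves of $\mathbf g_k$. Put $T_k=t_k^{1.1}$. Then (1)
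holds. If (2) failed for infinitely many $k$, then along an ultrafilter containing these $k$,
\eqref{eq:commute} would make $[g_k,h_k]-\id$ negligible with respect to $t_k$. But its norm is at
least $e^{-t_k}$.
\end{proof}

\section{Invariant sets}

In this section the action of $\Gamma$ on $X$ is separated, and $E\subset X$ is a measurable
invariant set.

\subsection{Local constancy}
Fix a Zassenhaus chart and the data of Proposition~\ref{prop:ladder}. Let $Q=[-1,1]^2$ be the real
square in the chart. We omit the index $k$ when it is fixed, and write
$$J=\omega(V,W),\qquad r_k=T_k^{-14}.$$
A point $x\in Q$ is {\em $k$-good\/} if $|J(x)|\ge e^{-T^2}$ and each of $f=J,V,W$ satisfies
\begin{equation}\label{eq:good}
|f(z)-f(x)|\le C|f(x)|/T\qquad\text{for all complex $z$ with } |z-x|\le r_k .
\end{equation}

\begin{lem}\label{lem:good}
For a suitable constant in \eqref{eq:good}, the points of $Q$ which are not $k$-good form a set of area
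$O(1/T_k)$.
\end{lem}
\begin{proof}
A subharmonic function $v\le0$ on the disc $|\zeta|<2$ satisfies
$\int_{-1}^1|v|\le C|v(\zeta_0)|$ whenever $|\zeta_0|\le1$, by the Riesz representation.
Apply this to $\log|J|$ in each variable in turn. It gives $\int_Q\big|\log|J|\big|\le CT$. Hence
$|J|\ge e^{-T^2}$ off a set of area $O(1/T)$.

Approximate $J$ and the components of $V$ and $W$ on $\Delta_{3/2}$, with error $e^{-T^3}$, by Taylor
polynomials of degree $D=O(T^3)$. Let $P$ be one of the $O(D^2)$ nonzero partial derivatives, of any
order, of these polynomials. On a line parallel to the $i$-th axis, $|\partial_iP|>T^{13}|P|$ can hold
only within distance $DT^{-13}$ of a root of $P$. The union of all these exceptional sets therefore has area
$O(D^4T^{-13})=O(1/T)$. Off this union, each Taylor polynomial $P$ satisfies
$|\partial^\alpha P(x)|\le T^{13|\alpha|}|P(x)|$ for all $\alpha$. Expanding about $x$ gives
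\eqref{eq:good} for $P$. The approximation error is harmless, because $|V(x)|$ and $|W(x)|$ are at least
$|J(x)|\ge e^{-T^2}$.
\end{proof}

Let $d(x,r)$ be the proportion of the real disc of radius $r$ about $x$ which lies in $E$. The error in the
next lemma is multiplicative, so the lemma is informative however small this proportion is.

\begin{lem}\label{lem:harnack}
If $k$ is large and $x$ is $k$-good, then
$$d(x,r_{k+1}/40)=d(x,r_k/40)\,\big(1+O(1/T_k)\big).$$
\end{lem}
\begin{proof}
Let $m$ be area restricted to $E$, and let $D(r)$ be the real disc of radius $r$ about $x$.
Interchanging $g$ and $h$ if necessary, assume $j=J(x)>0$. Let $H,H'$ be Hamiltonians of $V,W$, with
signs chosen so that
$$VH=WH'=0,\qquad VH'=WH=J .$$
The map $\Pi=(H,H')$ has Jacobian $\pm J$. It is injective on $D(r_k/10)$. Indeed $V$ is almost constant by
\eqref{eq:good}, so two points of this disc with the same value of $H$ are joined by an orbit segment of $V$ in
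$D(r_k)$, along which $H'$ is strictly monotone.

Put $K=T^7$ and $n=\lfloor T^3\rfloor$. For $p\in D(r_k/20)$ and $L\le2K$, let
$$R(p,L)=\{y\in D(r_k/10):\ |\Pi(y)-\Pi(p)|_\infty\le Lj\}.$$
Every value in the corresponding square is reached from $p$ by following $W$ and then $V$, for times at most
$2L$. So $\Pi$ maps $R(p,L)$ onto this square, and $R(p,L)$ has diameter $O(L\delta)$.

\smallskip
{\em Step 1: doubling.}
The maps $g,h$ differ from $\exp V,\exp W$ by at most $\epsilon=\exp(-\delta^{-1/4})$, which is smaller than
$e^{-T^5}$. So $g$ increases $H'$ by an amount between $0.9j$ and $1.1j$, and changes $H$ by $O(\epsilon)$. The same
holds for $h$ with $H$ and $H'$ interchanged. Thus each point of $R(p,2K)$ is carried into $R(p,2)$ by some $g^ah^b$
with $|a|,|b|\le3K$. Since $m$ is invariant,
\begin{equation}\label{eq:doubling}
m(R(p,2K))\le CK^2\,m(R(p,2)).
\end{equation}

\smallskip
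{\em Step 2: an almost constant average.}
Fix a function $\chi:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$, satisfying the Gevrey
bounds $|\chi^{(i)}|\le C^{i+1}(i!)^2$. With $(\alpha,\beta)=\Pi(p)$, define
$$
u_p=\chi\Big(\frac{H-\alpha}{Kj}\Big)\chi\Big(\frac{H'-\beta}{Kj}\Big)\ \text{ on } D(r_k/10),
\qquad M(p)=\int u_p\,J\,dm ,
$$
and extend $u_p$ by zero. By \eqref{eq:doubling},
\begin{equation}\label{eq:M}
m(R(p,2K))\le CK^2M(p)/j .
\end{equation}
Let $\phi_s$ be the flow of $V$, and put $\Phi(s)=\int u_p\circ\phi_s\,dm$ for $0\le s\le n$. The integrand is
supported in $R(p,2K)$. Regarding $M$ as a function of $(\alpha,\beta)$, we have
$$\Phi'(0)=\int Vu_p\,dm=-\partial M/\partial\beta .$$

For an integer $s\le n$, the maps $\phi_s$ and $g^s$ differ by $O(n\epsilon)$. The function $u_p$ has Lipschitz
constant $O(1/j)$, and $\int u_p\circ g^s\,dm=\Phi(0)$. Therefore
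$$|\Phi(s)-\Phi(0)|\le e^{-T^4}\,m(R(p,2K))\qquad(s=1,\dots,n).$$
For $y\in R(p,2K)$, the function $s\mapsto(H'(\phi_sy)-\beta)/(Kj)$ is holomorphic and bounded on $|s|<2K$, by
\eqref{eq:good}. Gevrey bounds persist under composition with analytic functions, and $H\circ\phi_s=H$. Hence, on $[0,n]$,
$$
|\Phi^{(n+1)}|\le C\Big(\frac{C(n+1)^2}{K}\Big)^{n+1}m(R(p,2K))\le\Big(\frac CT\Big)^{n+1}m(R(p,2K)).
$$
Newton's interpolation formula at $0,1,\dots,n$ bounds $|\Phi'(0)|$ by
$$2^{n+1}\max_{s=1,\dots,n}|\Phi(s)-\Phi(0)|+\max_{[0,n]}|\Phi^{(n+1)}|\ \le\ e^{-n}\,m(R(p,2K)).$$
Together with \eqref{eq:M} and $j\ge e^{-T^2}$, this gives $|\partial M/\partial\beta|\le e^{-T^3/2}M$. The same
argument with $h$ and $W$ bounds $\partial M/\partial\alpha$. Since $\Pi$ has derivative $O(\delta)$, it follows that
$$M=M_0\big(1+O(1/T)\big)\quad\text{on } D(r_k/20)$$
for a constant $M_0\ge0$.

\smallskip
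{\em Step 3: passing to discs.}
Put $M_1=(Kj\int\chi)^2$, and let $r\le r_k/30$. Change variables by $\Pi$ in the integral
$\int_{D(r)}u_p(y)J(p)\,dp$. It is at most $M_1$ for all $y$. It equals $M_1$ if $y\in D(r-CK\delta)$, and vanishes
if $y\notin D(r+CK\delta)$. By Fubini's theorem,
$$
M_1\int_{D(r-CK\delta)}J\,dm\ \le\ \int_{D(r)}M(p)J(p)\,dp\ \le\ M_1\int_{D(r+CK\delta)}J\,dm .
$$
Now $J=j(1+O(1/T))$, and $K\delta\le r_{k+1}/T$ by Proposition~\ref{prop:ladder}(1). Hence
$d(x,r)=(M_0/M_1)(1+O(1/T))$ for all $r$ between $r_{k+1}/40$ and $r_k/40$.
\end{proof}

\begin{prop}\label{prop:local}
Almost every point of $Q$ has a neighborhood on which the indicator function of $E$ is almost everywhere constant.
\end{prop}
\begin{proof}
We have $\sum1/T_k<\infty$. By Lemma~\ref{lem:good} and the Borel--Cantelli lemma, almost every $x\in Q$ is $k$-good for
all large $k$. Almost every $x$ is also a density point of $E$ or of its complement; by symmetry assume the latter. Then
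$d(x,r_k/40)\to0$. The product of the factors in Lemma~\ref{lem:harnack} converges to a nonzero limit. So
$d(x,r_k/40)=0$ for all large $k$.
\end{proof}

\subsection{Lyapunov exponents}
Let $\xi=(f_1,f_2,\dots)$ be independent random elements, each uniformly distributed on the two generators of $\Gamma$
and their inverses. Put $F_n=f_n\cdots f_1$. By the ergodic theory of random maps \cite{LQ}, for almost every $x$ the limit
$$\lambda(x)=\lim_{n\to\infty}\frac1n\log\|DF_n(x)\|\ \ge0$$
exists almost surely and does not depend on $\xi$. The function $\lambda$ is $\Gamma$-invariant.

\begin{lem}\label{lem:zero}
If $\lambda(x)=0$, then $x$ is the center of a Zassenhaus chart.
\end{lem}
\begin{proof}
Cover $X$ by finitely many real-analytic charts in which $\omega$ is standard, and complexify them. At each point use a
translate of one of these charts, centered at that point, with a domain of uniform size. Put $\kappa=1/1000$ and
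$R=e^{-4\kappa n}$. For large $n$, with probability at least $1/2$, the matrices $A_i=DF_i(x)$ satisfy
$\|A_i\|\le e^{\kappa n}$ for all $i\le n$. Their inverses satisfy the same bound, since $\det A_i=1$.

For such $\xi$ and for complex $z$ with $|z|\le10R$, put $z_i=A_i^{-1}F_i(z)$. Taylor's formula gives
$|z_{i+1}-z_i|\le Ce^{3\kappa n}|z_i|^2$. By induction the orbit stays in the charts, and
\begin{equation}\label{eq:affine}
F_n(z)=A_n\big(z+o(R)\big)\qquad(|z|\le10R).
\end{equation}

By Kesten's theorem, $F_n$ takes any given value with probability at most $(\sqrt3/2)^n$. So \eqref{eq:affine} holds for at
least $\frac12(2/\sqrt3)^n$ distinct elements. Sort them according to the chart used at $F_n(x)$, the position of $F_n(x)$
to precision $e^{-6\kappa n}$, and the matrix $A_n$ to precision $e^{-2\kappa n}$. There are $O(e^{24\kappa n})$ classes, so
one class contains exponentially many elements. For $F,F'$ in that class, \eqref{eq:affine} shows that $F^{-1}F'$ has size
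$o(R)$ on the polydisc of radius $4R$.

We have found exponentially many such elements, each of word length at most $2n$. A cyclic subgroup of $\Gamma$ contains at most
$4n+1$ elements of length at most $2n$. So two of them do not commute. Magnify the chart by $1/R$.
\end{proof}

A {\em pencil in $E$\/} is a non-atomic probability measure $\nu$ on a family of pairwise disjoint arcs $\gamma:[0,1]\to X$, with
uniformly bounded Lipschitz constants, such that
$$\int\gamma_*(ds)\,d\nu(\gamma)\ \le\ C\,\mu|_E .$$
A {\em grid in $E$\/} is a pair of pencils in $E$ lying in one coordinate square. The first must consist of graphs of slope less
than $1/2$ joining the left side to the right side. The second must have the same form with the coordinates interchanged.

\begin{prop}\label{prop:grid}
If $\mu(E)>0$, there is a grid in $E$.
\end{prop}
\begin{proof}
Suppose $\lambda=0$ on a subset of $E$ of positive measure. By Lemma~\ref{lem:zero} and Proposition~\ref{prop:local}, $E$ contains an
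open square up to a null set. Take its horizontal and vertical segments.

Otherwise $\lambda>0$ almost everywhere on $E$. Let $L(\xi,x)$ be the Oseledets stable line, on which the exponent is
$-\lambda(x)$. Suppose that for almost every $x\in E$ this line is almost surely equal to a line $L(x)$ independent of $\xi$.
Then the field $L$ is invariant under the generators and their inverses, and
$$-\int_E\lambda\,d\mu=\frac14\sum_f\int_E\log\|Df|_L\|\,d\mu ,$$
where $f$ runs over these four elements. The terms for $f$ and $f^{-1}$ cancel, which is a contradiction. So the pairs $(\xi,\xi')$ for
which $L(\xi,x)\ne L(\xi',x)$ on a subset of $E$ of positive measure have positive probability.

We use Pesin theory for random diffeomorphisms \cite[Chapter III]{LQ} in the following form. For almost every $\xi$, the set
$\{\lambda>0\}$ is, up to a null set, a countable union of compact blocks. The points $y$ of a block have local stable manifolds of
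uniform size. These are arcs tangent to $L(\xi,y)$, varying continuously with $y$ in the $C^1$ topology, and two which meet lie on the same global stable
curve. Near a density point of the block, their holonomy between nearby transversals is absolutely continuous, with Jacobian between $1/2$
and $2$.

Choose a typical pair $(\xi,\xi')$ as above, and a block for each, whose intersection $Y$ with $E$ has a density point $x$ at which the two
stable lines differ. Take these lines as coordinate axes at $x$. In a small square about $x$, the $\xi$-stable manifolds of the points of
$Y$ very near $x$ are disjoint graphs of slope less than $1/2$. Let $\nu$ be the measure on these graphs given by length on the central
vertical segment. By the bound on the Jacobian, $\int\gamma_*(ds)\,d\nu$ is comparable with area on the union of the graphs. In particular
$\nu$ is nonzero and non-atomic.

It remains to apply Hopf's argument. For a continuous function $\varphi$, the averages $\frac1n\sum_{i\le n}\varphi(F_iy)$ converge, for
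almost every $(\xi,y)$, to the conditional expectation of $\varphi$ on the $\Gamma$-invariant sets. The limit is constant along stable
manifolds. Approximate the indicator function of $E$ in $L^1$ by a sequence of such $\varphi$. We find a conull set in which two points on the same
$\xi$-stable manifold are both in $E$ or both outside it. So $\nu$-almost every graph lies, up to zero length, either in $E$ or in its
complement. Those in $E$ have positive measure, since the graphs cover a subset of $Y$ of positive area. Restricting $\nu$ to them and normalizing
gives a pencil in $E$. The same construction for $\xi'$ completes the grid.
\end{proof}

\begin{lem}\label{lem:disjoint}
If $\nu$ is a pencil in $E$ and $\nu'$ is a pencil in $X\setminus E$, then $\nu\times\nu'$-almost every pair of arcs is disjoint.
\end{lem}
\begin{proof}
If $\gamma$ meets $\gamma'$, then for small $r$ the set of $(s,s')$ with $|\gamma(s)-\gamma'(s')|<r$ has measure at least $r^2/C$. So the
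probability of meeting is at most
$$Cr^{-2}\,(\mu\times\mu)\{(y,y')\in E\times(X\setminus E):\ |y-y'|<r\}.$$
This tends to zero with $r$, by the Lebesgue density theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Ergodicity implies topological transitivity. Conversely, suppose $0<\mu(E)<1$. By Proposition~\ref{prop:grid} there are grids in $E$ and in
$X\setminus E$. Draw an infinite independent sequence of arcs from each of the four pencils. Let $Z$ be the union of the arcs drawn for $E$, and
$Z'$ the union of the others. The image under $\Gamma$ of a pencil in $E$ is a pencil in $E$. So by Lemma~\ref{lem:disjoint} we may assume
$$gZ\cap Z'=\emptyset\qquad\text{for all } g\in\Gamma .$$
We may also assume that the arcs drawn are distinct. Then each of $Z,Z'$ is connected and contains the boundaries of infinitely many disjoint open
quadrilaterals.

Fix one such boundary in $Z$ and one in $Z'$. Let $a>0$ be less than the area of each side of each of these two curves. Choose open quadrilaterals
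$D,D'$ of area less than $a$, with $\partial D\subset Z$ and $\partial D'\subset Z'$.

The connected set $gZ$ misses $\partial D'$. It cannot lie inside $D'$, because it contains a Jordan curve both of whose sides have area greater
than $a$. Hence $\partial(gD)$ misses $\overline{D'}$. Likewise $\partial D'$ misses $\overline{gD}$. It follows that $gD\cap D'=\emptyset$ for all
$g\in\Gamma$, so the action is not topologically transitive.
\end{proof}

\section{Ergodicity}

For $p=(p_0,p_1,p_2,p_3)\in\C^4$, let $S_p\subset\C^3$ be the irreducible cubic surface
\begin{equation}\label{eq:cubic}
x_1^2+x_2^2+x_3^2+x_1x_2x_3=p_1x_1+p_2x_2+p_3x_3+p_0 .
\end{equation}
For $\{i,j,k\}=\{1,2,3\}$, the involution $\sigma_i$ replaces $x_i$ by $x_i'=p_i-x_jx_k-x_i$. On $S_p$,
\begin{equation}\label{eq:vieta}
x_i+x_i'=p_i-x_jx_k,\qquad x_ix_i'=x_j^2+x_k^2-p_jx_j-p_kx_k-p_0 .
\end{equation}
We recall some standard facts \cite{CL,Ca}. The $\sigma_i$ generate the free product of three groups of order two. The words of even length form a free
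group $\Lambda$, the level two subgroup of $\mathsf{PSL}(2,\Z)$, and they preserve the form
$$\omega=\frac{dx_1\wedge dx_2}{2x_3+x_1x_2-p_3}.$$
An element of $\Lambda$ is {\em loxodromic\/} if its matrix is hyperbolic, or equivalently if its cyclic reduction involves all three letters. By ping-pong,
every non-abelian subgroup of $\Lambda$ contains a free group of rank two whose nontrivial elements are all loxodromic.

Let $P$ be either $\C^4$ or the line $p_1=p_2=p_3=0$. For real $p\in P$, a {\em real sphere\/} is a $\Lambda$-invariant component $X$ of the real locus
of $S_p$ which lies in the smooth locus and is diffeomorphic to $S^2$.

\begin{lem}\label{lem:sep}
The action of $\Lambda$ on a real sphere $X$ is separated.
\end{lem}
\begin{proof}
Let $U_i$ be the set where $|x_i|$ is the largest of the three moduli, and all three are at least $4+\sum|p_j|$. For $j\ne i$, the first formula in
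\eqref{eq:vieta} shows that $\sigma_j$ maps $U_i$ into $U_j$ and at least doubles the largest modulus. Fix smooth points $y_i\in U_i\cap S_p$ for $i=1,2$.
Then every nontrivial reduced word $g$ moves one of these points a distance at least $1$.

Choose a connected relatively compact open subset $\Omega$ of the smooth locus of $S_p$, containing $X$, $y_1$ and $y_2$. The map $g-\id$ is bounded on $\Omega$
by $\exp(C^{|g|})$. Since $X$ is a totally real surface, the two constants theorem gives a fixed $\theta\in(0,1)$ with
$$1\le\max_X|g-\id|^\theta\cdot\exp(C^{|g|}).\qedhere$$
\end{proof}

\begin{lem}\label{lem:proper}
Let $g$ be loxodromic. Its fixed points on $S_p$ are bounded uniformly for $p$ in a bounded set.
\end{lem}
\begin{proof}
We may assume $g$ is cyclically reduced. Applying its letters in turn to a fixed point gives a cycle of points. Suppose there is a sequence of such cycles whose largest
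coordinate has modulus $R\to\infty$. Pass to a subsequence, and renumber, so that $|x_3|=R$ at a definite point of the cycle. The two letters adjacent to this
point differ, so we may assume that one of them is $\sigma_1$.

By the first formula in \eqref{eq:vieta}, $x_2$ is bounded there. By the second, $x_1$ and $x_1'$ both have modulus comparable with $R$. The next letter in the cycle
cannot be $\sigma_2$, as that would produce a coordinate of order $R^2$. So it is $\sigma_3$, and the argument repeats with the indices $1$ and $3$ interchanged.
Thus $\sigma_2$ never occurs, a contradiction.
\end{proof}

\begin{prop}\label{prop:generic}
For almost every real $p\in P$, every periodic point of every loxodromic element, on any real sphere in $S_p$, is either hyperbolic or elliptic with Diophantine
rotation number.
\end{prop}
\begin{proof}
It suffices to treat the fixed points of one loxodromic element $g$. Let $Y\subset P\times\C^3$ be the variety of pairs $(p,y)$ with $y\in S_p$ and $g(y)=y$. By
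Lemma~\ref{lem:proper}, the projection $Y\to P$ is proper, hence finite. Regard $g$ as an automorphism of $\C^3$, and let $\tau=\tr\,Dg-1$, a regular function on $Y$.
At a smooth point of $S_p$, this is the trace of $Dg$ on the tangent plane.

The Cayley parameter $p^*=(4,0,0,0)$ lies in $P$. The map
$$(u,v)\longmapsto\big(-u-u^{-1},\,-v-v^{-1},\,-uv-(uv)^{-1}\big)$$
identifies $S_{p^*}$ with the quotient of $(\C^*)^2$ by inversion. It turns $g$ into the monomial map of a hyperbolic matrix $A$. At a smooth fixed point,
$\tau=\pm\tr\,A$. At each of the four singular points, the derivative on $\C^3$ is conjugate to the symmetric square of $A$, so $\tau=\tr\,A^2$. Thus $|\tau|>2$ on
the whole fiber of $Y$ over $p^*$.

An irreducible component of $Y$ which dominates $P$ maps onto $P$, and so meets this fiber. On such a component, $\tau$ is therefore nonconstant or is a constant of
modulus greater than $2$. Away from a proper algebraic subset of $P$, the map $Y\to P$ is a covering by these components. Each local branch of $\tau$ is then an analytic
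function of $p$ with the same alternative. So, for almost every real $p$, no branch takes a value in the null set
$$\{2\cos2\pi\alpha:\ \alpha\text{ rational or Liouville}\}.\qedhere$$
\end{proof}

\begin{lem}[Ushiki \cite{Us}]\label{lem:ushiki}
An element of $\Lambda$ has no saddle connection between hyperbolic periodic points of a real sphere.
\end{lem}
\begin{proof}
The complex stable and unstable manifolds are injectively immersed copies of $\C$. If they shared an arc, we could glue them along the open set where their germs agree.
The result would be a connected Riemann surface properly containing $\C$, hence the Riemann sphere, with a nonconstant holomorphic map to $\C^3$.
\end{proof}

We need two further published results. An elliptic periodic point is {\em Moser stable\/} if it has arbitrarily small closed disc neighborhoods which are invariant under
the return map, and on whose boundary that map is minimal. First, an elliptic point of a real-analytic area-preserving map with Diophantine rotation number is Moser stable
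\cite{Ru,FK}. Second, Mather \cite{Ma} proved the following. Let $f$ be an orientation- and area-preserving diffeomorphism of $S^2$ with no saddle connection, each of whose
periodic points is hyperbolic or Moser stable. Let $U$ be an invariant open disc whose complement has more than one point. Then $f$ has no periodic point on the circle of
prime ends of $U$.

\begin{prop}\label{prop:cubic}
For almost every real $p\in P$, every non-abelian subgroup of $\Lambda$ acts ergodically on every real sphere $X$ in $S_p$.
\end{prop}
\begin{proof}
Let $p$ satisfy Proposition~\ref{prop:generic}. It suffices to treat a free subgroup $\Gamma$ of rank two whose nontrivial elements are loxodromic. Its action is separated by
Lemma~\ref{lem:sep}. By Theorem~\ref{thm:general}, we need only prove topological transitivity.

If this fails, there are two disjoint nonempty invariant open sets. Choose components $U_1,U_2$ of these sets. Area is finite and invariant, so a subgroup $\Gamma_0$ of finite
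index preserves both components. Let $U$ be the component of $X\setminus\overline{U_2}$ which contains $U_1$. It is a $\Gamma_0$-invariant open disc, and its complement has interior.

The group $\Gamma_0$ acts by orientation-preserving homeomorphisms on the circle of prime ends of $U$. By Proposition~\ref{prop:generic} and Lemma~\ref{lem:ushiki}, Mather's
theorem applies to every nontrivial element. So the action on this circle is free. By H\"older's theorem \cite{Gh2}, a group acting freely on the circle is abelian. But $\Gamma_0$ is
a non-abelian free group.
\end{proof}

\subsection{The 4-holed sphere}
Let $(g,n)=(0,4)$, and let $x_1,x_2,x_3$ be the traces of $B_1B_2$, $B_2B_3$, $B_1B_3$. They satisfy \eqref{eq:cubic} with
\begin{gather*}
p_1=c_1c_2+c_3c_4,\qquad p_2=c_2c_3+c_1c_4,\qquad p_3=c_1c_3+c_2c_4,\\
p_0=4-c_1^2-c_2^2-c_3^2-c_4^2-c_1c_2c_3c_4 .
\end{gather*}
For almost every $c$, the space $\X_c$ is empty or is a real sphere in $S_p$ \cite{BG}, and its symplectic form is a constant multiple of the form $\omega$ above \cite{Go}. The
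mapping class group acts through a homomorphism onto $\Lambda$ with central kernel \cite{CL}. So a non-elementary subgroup has non-abelian image. The polynomial map $c\mapsto p$ is
dominant \cite{CL}, and hence pulls null sets back to null sets. Proposition~\ref{prop:cubic} applies with $P=\C^4$.

\subsection{The 1-holed torus}
Let $(g,n)=(1,1)$, and let $\alpha,\beta$ be standard generators of $\pi$. Let $-x_1,-x_2,-x_3$ be the traces of $\alpha,\beta,\alpha\beta$. They satisfy \eqref{eq:cubic} with
$p=(c+2,0,0,0)$. For $-2<c<2$, the space $\X_c$ is a real sphere, and its symplectic form is again a multiple of $\omega$ \cite{Go}. The squares of the Dehn twists along $\alpha$ and
$\beta$ act as $(\sigma_2\sigma_3)^{\pm1}$ and $(\sigma_1\sigma_3)^{\pm1}$. Together with the center of $\Mod$, which acts trivially, they generate a subgroup of finite index. So a
non-elementary subgroup contains a subgroup acting as a non-abelian subgroup of $\Lambda$. Proposition~\ref{prop:cubic} applies with $P$ the line $p_1=p_2=p_3=0$.

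\begin{rem}
Genericity of $c$ enters only through Mather's theorem. Whenever $\X_c$ is a real sphere, Theorem~\ref{thm:general} shows that a free subgroup of rank two in $\Lambda$ is ergodic
if and only if it is topologically transitive.
\end{rem}

These two cases together prove Theorem~\ref{thm:main}.

\end{document}
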